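\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\L{\mathcal L}
\def\S{\mathcal S}
\def\one{\mathbf 1}
\def\dd{\,\mathrm d}
\def\vol{\operatorname{vol}}
\def\Leb{\mathrm{Leb}}

\begin{document}
\title{\textbf{Interior points, H\"older densities and Non-concentration for typical self-affine sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T_1,\dots,T_m$ be invertible $d\times d$ matrices of norm less than $1/2$ with $\sum|\det T_i|>1$. In every dimension $d\geq2$, we prove the conjecture of Feng and Feng that the attractor of $\{T_ix+a_i\}$ has interior points for almost all translations. The matrices need not commute, and no irreducibility or domination is assumed. The main ingredient is a non-concentration property of the fibres of the coding map, expressed through the volume spanned by independent samples; a similar volume appears in Li's work on products of random matrices.
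\end{abstract}

\section{Introduction}

Let $T_1,\dots,T_m$ be elements of $\mathrm{GL}_d(\R)$ with $\|T_i\|<1/2$. For $a=(a_1,\dots,a_m)$ in $\R^{md}$, put $S^a_i(x)=T_ix+a_i$. The self-affine set $K_a$ is the unique non-empty compact set with $K_a=\bigcup_iS_i^aK_a$. Given a probability vector $p$ with positive entries, the self-affine measure $\nu_a$ is the stationary measure of the random walk which applies $S_i^a$ with probability $p_i$. Its support is $K_a$.

The study of these objects for Lebesgue almost every $a$ begins with Falconer \cite{Fal}, who computed the dimension of $K_a$. The bound $1/2$ on the norms comes from Solomyak \cite{Sol}. If $\sum|\det T_i|<1$, then $K_a$ is a null set. If $\sum|\det T_i|>1$, Jordan, Pollicott and Simon \cite{JPS} showed that $K_a$ has positive measure for almost every $a$.

\subsection*{Interior points}
An attractor of positive measure can have empty interior, even for similarities \cite{CJPPS}. Feng and Feng \cite[Section 1]{FF} conjectured that this does not happen typically: $\sum|\det T_i|>1$ should imply that $K_a$ has interior points for almost every $a$. Our first result confirms this.

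\begin{thm}\label{thm:int}
Let $d\geq2$, or let $d=1$ and $m\geq4$. Suppose that $\|T_i\|<1/2$ for all $i$ and $\sum_i|\det T_i|>1$. Then for almost every $a\in\R^{md}$, the set $K_a$ is the closure of its interior.
\end{thm}

\begin{rem}
The best earlier results that we know of are those of \cite{FF}. They give interior points if $\sum_{|u|=n}\|T_u^{-1}\|^{-d}|\det T_u|>1$ for some $n$, where $T_u$ runs over the products of length $n$, or if the $T_i$ commute and $\sum|\det T_i|^2>1$. Both conditions imply $\sum|\det T_i|^2>1$. For similarities, this means that the similarity dimension exceeds $2d$ rather than $d$. See \cite{Shm06} for an earlier result on a diagonal family.

The hypotheses of the conjecture force $m>2^d$. So exactly one case is left out of Theorem \ref{thm:int}, that of three maps on the line. Our method does not apply to it.
\end{rem}

\subsection*{Convergence of the transfer operator}
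Put $q_i=p_i/|\det T_i|$. The random walk acts on densities through the transfer operator
\[\L_af(x)=\sum_iq_i\,f\big((S_i^a)^{-1}x\big).\]
Fix a smooth compactly supported probability density $\varphi$ on $\R^d$.

\begin{thm}\label{thm:den}
Suppose that $m\geq4$, and that $\|T_i\|<1/2$ and $p_i<|\det T_i|$ for all $i$. Then for almost every $a$, the measure $\nu_a$ has a H\"older continuous density $f_a$, and there are $C,\eta>0$ depending on $a$ such that
\[\|\L_a^n\varphi-f_a\|_\infty\leq C2^{-\eta n}\quad\text{for all }n.\]
\end{thm}

Theorem \ref{thm:int} follows by taking $p_i$ proportional to $|\det T_i|$, since $K_a$ is then the closure of the open set $\{f_a>0\}$.

\begin{rem}
The condition on $p$ is sharp up to equality. If $p_i>|\det T_i|$, no density of $\nu_a$ is bounded near the fixed point of $S^a_i$. The factor two in the earlier threshold is the usual cost of deducing continuity from $L^2$ estimates, as in \cite{PS}. For homogeneous self-similar measures on the line, Shmerkin \cite{Shm19} obtained densities in $L^q$ for all finite $q$, which does not give interior points.
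\end{rem}

\subsection*{Non-concentration}
Let $\Sigma=\{1,\dots,m\}^{\mathbb N}$ carry the Bernoulli measure $\P=p^{\mathbb N}$. For a finite or infinite word $w$, define a linear map $M_w:\R^{md}\to\R^d$ by
\[M_wa=a_{w_1}+T_{w_1}a_{w_2}+T_{w_1}T_{w_2}a_{w_3}+\cdots.\]
The coding map $\pi_a(w)=M_wa$ sends $\P$ to $\nu_a$. Let $\P_{a,y}$ be the conditional measure of $\P$ on the fibre $\pi_a^{-1}(y)$. Words in one fibre give the same point. The next result says that these points move independently when $a$ varies.

\begin{thm}[Non-concentration]\label{thm:nc}
Suppose that $\|T_i\|<1/2$ and $p_i<|\det T_i|$ for all $i$, and put $k=m-d$. For almost every $a$, for $\nu_a$-almost every $y$ and for $\P_{a,y}^{\otimes k}$-almost every $(w^1,\dots,w^k)$, the linear map
\begin{equation}\label{equ:Phi}
\Phi_{w^1,\dots,w^k}:\R^d\times\R^{md}\to\R^{kd},\qquad(x,b)\mapsto(x-M_{w^l}b)_{1\leq l\leq k},
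\end{equation}
is surjective.
\end{thm}

\begin{rem}
The number $m-d$ is optimal. If the $T_i$ are scalars, then $M_w$ is given by a vector of $\R^m$, which satisfies $d+1$ independent affine equations on each fibre.
\end{rem}

The plan of deriving a power decay from such a statement also appears in Li \cite{Li}. He obtains Fourier decay of Furstenberg measures from the non-concentration of a cocycle near affine subspaces. To treat all subspaces together, he considers the volume spanned by independent samples, and he linearises polynomial conditions in auxiliary representations \cite[Section 3]{Li}. We work inside the fibres of $\pi_a$, where the volume is the Jacobian of \eqref{equ:Phi}.

In \cite{Li}, non-concentration is the input of a sum-product theorem. Here there are enough independent samples for Fubini's theorem to play that role. A point where $\L_a^{n+1}\varphi-\L_a^n\varphi$ is large produces $k$ independent points with the same defect at an earlier time $j$. This multiplies the exponent of the exceptional set by $k$, while the lack of conformality costs a factor $n/j<\log_2m-d+2\leq k$. After finitely many repetitions the exceptional set is empty.

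Some ideas have known sources. Moreira and Yoccoz \cite{MY} produce interior points from many independent trials, with as many perturbation parameters as they need; Takahashi \cite{Tak} adapted this to self-similar sets. Iterating differences of successive smoothings is used for absolute continuity in \cite{JS}. The passage from large slices to invariant measures goes back to Furstenberg \cite{Fur}. Markov approximation is used in \cite{BSS} to treat all ergodic measures of a conformal family at once.

\subsection*{Paper organization}
Section \ref{sec:pre} contains the transversality estimates, and shows that the tails of two overlapping words are asymptotically independent. Section \ref{sec:nc} proves Theorem \ref{thm:nc}. In Section \ref{sec:ld}, an entropy argument carries this information from typical fibres to all slices. Theorem \ref{thm:den} is proved in Section \ref{sec:proof}.

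\subsection*{Notation}
Logarithms are to base $2$, and $|F|$ is the Lebesgue measure of a set $F$. For a word $u$, we write $|u|$ for its length, $u|n$ for its prefix of length $n$ and $[u]$ for its cylinder. The symbols $T_u,p_u,q_u,S^a_u$ denote the products along $u$. Thus $S_u^ax=T_ux+M_ua$ and $M_{uw}=M_u+T_uM_w$. We omit the index $a$ in $S_u^a$ when it is clear. The shift is $\sigma$.

We always assume $\|T_i\|<1/2$ and $q_i<1$. Fix a ball $A\subset\R^{md}$ centred at $0$, of radius at least $1$. It suffices to consider $a\in A$. Fix a closed ball $B_0\subset\R^d$ centred at $0$, containing the support of $\varphi$, such that $S_i^aB_0\subset B_0$ for all $i$ and $a\in2A$. The ball $B=2B_0$ has the same property. We write $f\ll g$ if $f\leq Cg$. The constant $C$ may change from line to line and depends only on $T_i,p,\varphi,A,B$, unless stated otherwise.

\section{Self-affine measures and their fibres}\label{sec:pre}

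\subsection{Transversality}
For a linear map $\Phi:\R^N\to\R^n$, let $\vol(\Phi)=\det(\Phi\Phi^*)^{1/2}$ be the volume spanned by its rows. If $\Phi$ is surjective, $Q$ is a cube of side $\rho$ and $F\subset\R^n$ is Borel, Fubini's theorem gives
\begin{equation}\label{equ:vol}
|Q\cap\Phi^{-1}F|\leq C_N\,\rho^{N-n}|F|/\vol(\Phi).
\end{equation}
The next two lemmas are essentially in \cite{Sol} and \cite{FF}.

\begin{lem}\label{lem:trans}
Let $u,v$ be words, neither a prefix of the other, with longest common prefix $z$. Then $|T_z^*\xi|\ll|(M_u-M_v)^*\xi|$ for all $\xi\in\R^d$, and
\[|\{a\in2A:(M_u-M_v)a\in F\}|\ll|F|/|\det T_z|.\]
\end{lem}
\begin{proof}
We can assume that $z$ is empty. Let $t=\max\|T_i\|$. In $(M_u-M_v)a$, the coefficients of $a_{u_1}$ and $a_{v_1}$ are $I+U$ and $-I+U'$, with $\|U\|+\|U'\|\leq2t/(1-t)$. As $t/(1-t)<1$, one of them has a uniformly bounded inverse. This gives the first claim, and the second follows from \eqref{equ:vol}.
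\end{proof}

\subsection{Densities and conditional measures}
Put $f_{a,n}=\L_a^n\varphi$. This is the average, with weights $p_u$, of the images of the density $\varphi$ under the maps $S_u^a$ with $|u|=n$.

\begin{lem}\label{lem:L2}
For almost every $a\in2A$, the measure $\nu_a$ has a density $f_a\in L^2$. There is $\kappa>0$ such that $\int_{2A}\|f_{a,n}-f_a\|_2^2\dd a\ll2^{-\kappa n}$.
\end{lem}
\begin{proof}
We have $\hat f_{a,n}(\xi)=\sum_{|u|=n}p_ue^{-i\xi\cdot M_ua}\hat\varphi(T_u^*\xi)$. Integrate $|\hat f_{a,n}(\xi)|^2$ against a smooth cutoff in $a$. A pair $u,v$ with longest common prefix $z$ contributes $\ll p_up_v(1+|T_z^*\xi|)^{-d-2}$. This follows from Lemma \ref{lem:trans} if $u\neq v$, and from the decay of $\hat\varphi$ if $u=v$. Hence for $0<s\leq1$,
\[\int_{2A}\int|\hat f_{a,n}(\xi)|^2(1+|\xi|)^s\dd\xi\dd a\ll\sum_zp_z^2\frac{\|T_z^{-1}\|^s}{|\det T_z|}\leq\sum_{j\geq0}\Big(\max_iq_i\|T_i^{-1}\|^s\Big)^j.\]
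The sum is finite for small $s$. By Fatou's lemma, $\hat\nu_a$ satisfies the same bound. Also $|\hat f_{a,n}(\xi)-\hat\nu_a(\xi)|\ll2^{-n}|\xi|$. Splitting at $|\xi|=R$, we bound the integral in the lemma by $C(R^{d+2}4^{-n}+R^{-s})$. Take $R=2^{n/(d+2)}$.
\end{proof}

We choose $f_a(y)$ jointly Borel and put $\Omega_a=\{f_a>0\}$. Since $f_a=\L_af_a$, we have $S_i\Omega_a\subset\Omega_a$ up to a null set. For almost every $y\in\Omega_a$,
\begin{equation}\label{equ:cond}
\P_{a,y}[u]=q_uf_a(S_u^{-1}y)/f_a(y).
\end{equation}
Indeed, the right side integrates over $F$, with respect to $\nu_a$, to $\P([u]\cap\pi_a^{-1}F)$. This formula gives the \emph{Markov property}: conditioning $\P_{a,y}$ on $[u]$ and deleting the prefix $u$ yields $\P_{a,S_u^{-1}y}$.

\subsection{Overlapping pairs}
Let $\Lambda$ be the restriction to $\{w_1\neq w_1'\}$ of the finite measure
\[\int_A\int f_a(y)^2\;\delta_a\otimes\P_{a,y}\otimes\P_{a,y}\dd y\dd a\]
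on triples $(a,w,w')$. It is symmetric in $w,w'$ and is carried by $\{\pi_aw=\pi_aw'\}$.

\begin{lem}\label{lem:marg}
Under $\Lambda$, the marginal of $(w,w')$ is at most $C\,\P\otimes\P$. The marginal of $(a,w)$ is absolutely continuous with respect to $\Leb\otimes\P$. The marginal of $a$ is equivalent to Lebesgue measure on $A$.
\end{lem}
\begin{proof}
If $u_1\neq v_1$, then by \eqref{equ:cond},
\[\Lambda(A\times[u]\times[v])=\int_A\int q_uf_a(S_u^{-1}y)\,q_vf_a(S_v^{-1}y)\dd y\dd a.\]
With $f_{a,n}$ in place of $f_a$, this becomes a sum over $|u'|=|v'|=n$ of terms
\[p_{uu'}p_{vv'}\int_Ah\big((M_{uu'}-M_{vv'})a\big)\dd a,\]
where $h$ is a probability density depending on the words. By Lemma \ref{lem:trans}, the sum is $\ll p_up_v$. Lemma \ref{lem:L2} lets us pass to the limit.

The marginal of $(a,w)$ is at most $f_a(\pi_aw)\dd a\dd\P(w)$. Finally, suppose that for some $a$ the first letter is constant under almost every $\P_{a,y}$. Then \eqref{equ:cond} gives $f_a(\pi_aw)=q_{w_1}f_a(\pi_a\sigma w)<f_a(\pi_a\sigma w)$ almost surely. This contradicts the invariance of $\P$.
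\end{proof}

Let $A_0\subset A$ have positive measure, and let $(a,w,w')$ have the law of $\Lambda$ conditioned on $a\in A_0$. Let $\tau_j$ be bounded stopping times on $\Sigma$ with $\min\tau_j\to\infty$. Put
\[u=w|\tau_j(w),\quad v=w'|\tau_j(w'),\quad x_j=\pi_a(\sigma^{|u|}w),\quad x_j'=\pi_a(\sigma^{|v|}w').\]
Thus $S_ux_j=S_vx_j'$. Let $Y_j$ be a function of $(u,v)$ with values in a fixed compact metric space.

\begin{lem}[Independence of the tails]\label{lem:ind}
Along a subsequence, $(a,Y_j,x_j,x_j')$ converges in law to a limit $(a,Y,x,x')$ with the following properties.
\begin{itemize}
\item[(1)] Given $(a,Y)$, the points $x,x'$ are independent with law $\nu_a$.
\item[(2)] Let $Z$ be continuous with values in $\R^d$, such that $Z(Y_j)$ depends only on $u$. Let $\Psi$ be a bounded Borel function. Then the convergence holds jointly with that of $\Psi(a,x_j+Z(Y_j))$ to $\Psi(a,x+Z(Y))$. Finitely many such variables, and their analogues for $(v,x_j')$, can be included together.
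\item[(3)] If $Z$ is continuous with values in a compact metric space and $Z(Y_j)$ depends only on $u$, then the law of $(a,Z(Y))$ is absolutely continuous with respect to $\Leb\otimes\varrho$ for some probability measure $\varrho$.
\end{itemize}
\end{lem}
\begin{proof}
Let $F$ be continuous on $\R^{md}$. By Lemma \ref{lem:marg}, the $(w,w')$-marginal of $F(a)\one_{A_0}(a)\Lambda$ has a bounded density with respect to $\P\otimes\P$. Approximate this density in $L^1$ by a function of finitely many letters. Under $\P\otimes\P$, the two shifted words are independent of $(u,v)$ and have law $\P\otimes\P$. So in the limit they have this law and are independent of $(a,Y)$. Since $\pi_a(w)$ is continuous in $(a,w)$, we get (1).

Under $\Leb\otimes\P$, the density of $(a,x_j+Z(Y_j))$ is an average of translates of $f_a$ in the second variable. These densities are bounded in $L^2$. By Lemma \ref{lem:marg}, the corresponding laws under $\Lambda$ are therefore uniformly absolutely continuous. Lusin's theorem now reduces (2) to continuous $\Psi$.

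For (3), let $\varrho$ be a limit of the laws of $Z(Y_j)$ under $\P$. Given $\epsilon>0$, the law of $(a,w)$ is at most $C_\epsilon\Leb\otimes\P$ plus a measure of mass $\epsilon$. So the limit law is at most $C_\epsilon\Leb\otimes\varrho$ plus a measure of mass $\epsilon$.
\end{proof}

\section{Non-concentration condition}\label{sec:nc}
Choose a composition series of $\R^d$ for the action of the $T_i$. Fix one of its irreducible quotients $E$, of dimension $e$. Let $\bar T_i$ and $\bar M_w:E^m\to E$ be the induced maps. We will exclude three kinds of degeneracy of $\bar M_w$ along the fibres, each case being reduced to the previous one.

\subsection{Parameters which do not separate the fibres}
Let $V_a$ be the space of $b\in E^m$ such that $w\mapsto\bar M_wb$ agrees almost surely with a function of $\pi_aw$.

\begin{prop}\label{prop:V}
For almost every $a$, we have $\dim V_a\leq d+e$.
\end{prop}

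Put $\psi_a(y)=\int\bar M_w\dd\P_{a,y}(w)$ for $y\in\Omega_a$, and $\psi_a(y)=0$ otherwise. This is a bounded Borel function of $(a,y)$. For $b\in V_a$, the function $\phi_b=\psi_a(\cdot)b$ satisfies
\begin{equation}\label{equ:phib}
\phi_b(S_ux)=\bar T_u\phi_b(x)+\bar M_ub\quad\text{for almost every }x\in\Omega_a.
\end{equation}
Let $\zeta\in E^*$ be non-zero and let $\Theta$ be a subspace of $\R^d$. Define $V_a(\zeta,\Theta)$ as the space of $b\in V_a$ for which there is $\epsilon>0$ such that, for every $z\in\Theta$ with $|z|<\epsilon$,
\begin{equation}\label{equ:inv}
\zeta\phi_b(x+z)=\zeta\phi_b(x)\quad\text{for almost every }x\in\Omega_a\cap(\Omega_a-z).
\end{equation}
As translations are continuous in $L^1$, it is equivalent to require this for almost every such $z$. Hence $V_a(\zeta,\Theta)$ is an increasing union of kernels of quadratic forms given by integrals, and it is a Borel function of $(a,\zeta,\Theta)$.

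\begin{lem}\label{lem:step}
Suppose that $\dim\Theta=r<d$ and $\dim V_a(\zeta,\Theta)\geq D$ for a set of $a$ of positive measure. Then there are $\zeta'\neq0$ and $\Theta'$, with $\dim\Theta'=r+1$, such that $\dim V_a(\zeta',\Theta')\geq D-1$ for a set of $a$ of positive measure.
\end{lem}
\begin{proof}
Let $A_0$ be a subset of positive measure of the given set, on which one $\epsilon$ works in \eqref{equ:inv} for all $b\in V_a(\zeta,\Theta)$. Fix $h\in\R^d\setminus\Theta$. Let $\tau_j(w)$ be the first $n$ for which
\[\operatorname{dist}(T_{w|n}^{-1}h,\,T_{w|n}^{-1}\Theta)\geq j.\]
Each new letter multiplies this distance by a factor in $[2,C]$. So the $\tau_j$ are as in Lemma \ref{lem:ind}.

For a stopped word $u$, define a linear map $O_u:\R^r\times\R\to\R^d$ as follows. On $\R^r$ it is an isometry onto $T_u^{-1}\Theta$. The vector $O_u(0,1)$ is the component of $T_u^{-1}h/j$ orthogonal to $T_u^{-1}\Theta$. For large $j$, these maps lie in a fixed compact set of injective maps, and
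\begin{equation}\label{equ:O}
T_uO_u(s,t)\in th/j+\Theta.
\end{equation}
Let $\zeta_u,\zeta_v$ be the functionals $\zeta\bar T_u,\zeta\bar T_v$ divided by the larger of their two norms. Apply Lemma \ref{lem:ind} to
\[Y_j=(O_u,\,O_v,\,\zeta_u,\,\zeta_v,\,\zeta_u/\|\zeta_u\|),\]
and denote the limit by $Y=(O_1,O_2,\zeta_1,\zeta_2,\hat\zeta)$.

Fix $s,s'\in\R^r$ and $t\in\R$, and put $z=O_u(s,t)$ and $z'=O_v(s',t)$. Let $y=S_ux_j=S_vx_j'$. By \eqref{equ:O}, the points
\[S_u(x_j+z)=y+T_uz\quad\text{and}\quad S_v(x_j'+z')=y+T_vz'\]
differ by an element of $\Theta$, of norm less than $\epsilon$ when $j$ is large. Given $(a,u,v)$, this element is fixed and the law of $y$ is absolutely continuous. So \eqref{equ:phib} and \eqref{equ:inv} show that, almost surely on the event $\{x_j+z\in\Omega_a,\ x_j'+z'\in\Omega_a\}$,
\[\zeta_u\big(\phi_b(x_j+z)-\phi_b(x_j)\big)=\zeta_v\big(\phi_b(x_j'+z')-\phi_b(x_j')\big)\quad\text{for all }b\in V_a(\zeta,\Theta).\]

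Let $\Pi_a$ be the orthogonal projection onto $V_a(\zeta,\Theta)$. Lemma \ref{lem:ind}(2), applied to $\Psi=(\one_{\Omega_a},\psi_a\Pi_a)$, carries this identity to the limit. We do so for rational $(s,s',t)$ and then use the continuity of translations in $L^1$. By Lemma \ref{lem:ind}(1), for almost every $(a,Y)$, all $(s,s',t)$ and all $b\in V_a(\zeta,\Theta)$, we obtain
\[\zeta_1\big(\phi_b(x+O_1(s,t))-\phi_b(x)\big)=\zeta_2\big(\phi_b(x'+O_2(s',t))-\phi_b(x')\big)\]
for Lebesgue almost every pair $(x,x')$ such that all four arguments lie in $\Omega_a$.

For small $(s,s',t)$, the allowed values of $x$ and of $x'$ form sets of positive measure. Both sides are then equal to a constant $c_b(t)$, which does not depend on $s$. The function $c_b$ is bounded. It is additive near $0$, since three nearby translates of $\Omega_a$ meet in positive measure. Hence $c_b(t)=t\,\ell(b)$ near $0$, for a linear form $\ell$. If $\zeta_1\neq0$, the kernel of $\ell$ lies in $V_a(\zeta_1,\operatorname{im}O_1)$.

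By symmetry, $\|\zeta_1\|=1$ with probability at least $1/2$, and in that case $\zeta_1=\hat\zeta$. So $\dim V_a(\hat\zeta,\operatorname{im}O_1)\geq D-1$ with positive probability. The pair $(\zeta_u/\|\zeta_u\|,O_u)$ depends only on $u$. Lemma \ref{lem:ind}(3) and Fubini's theorem therefore give a fixed pair $(\zeta',\Theta')$ as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:V}]
Suppose that $\dim V_a>d+e$ on a set of positive measure. We have $V_a=V_a(\zeta,\{0\})$. Applying Lemma \ref{lem:step} $d$ times, we find $\zeta\neq0$ and $a$ with $\dim V_a(\zeta,\R^d)>e$.

Let $b$ belong to this space. By \eqref{equ:phib} and \eqref{equ:inv}, the function $\zeta\bar T_u\phi_b$ is almost everywhere constant on $\Omega_a$ for every word $u$ of length at least some $n_0$. The functionals $\zeta\bar T_u$ with $|u|\geq n_0$ span a non-zero invariant subspace of $E^*$, hence all of $E^*$. So $\bar M_wb$ equals a constant $c\in E$, almost surely and then everywhere by continuity. This gives $b_i=c-\bar T_ic$ for all $i$. Such vectors $b$ form a space of dimension at most $e$, a contradiction.
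\end{proof}

\subsection{Equivariant subspaces}
For a subspace $W\subset E^m$, let $C_{a,W}(y)\subset E$ be spanned by the vectors $(\bar M_w-\bar M_{w'})b$, with $b\in W$ and $w,w'$ in the support of $\P_{a,y}$.

\begin{prop}\label{prop:C}
For almost every $a$ and every $W$ of dimension $d+e+1$, we have $C_{a,W}(y)=E$ for almost every $y\in\Omega_a$.
\end{prop}
\begin{proof}
The Markov property gives $C_{a,W}(S_iy)\supset\bar T_iC_{a,W}(y)$. Since $\P$ is invariant and ergodic, the dimension of $C_{a,W}(y)$ is almost everywhere a constant $r(a,W)$, and the inclusion is an equality. If $r(a,W)=0$, then $W\subset V_a$, which Proposition \ref{prop:V} excludes.

Suppose that the proposition fails. The function $r(a,W)$ is Borel. By measurable selection \cite[Theorem 18.1]{Kec}, there are a set $A_0$ of positive measure, an integer $0<r<e$ and a Borel map $a\mapsto W(a)$ on $A_0$ with $r(a,W(a))=r$. Let $c(a,y)$ be a Borel choice of unit vector in the line $\wedge^rC_{a,W(a)}(y)$. Then $c(a,S_iy)$ is proportional to $(\wedge^r\bar T_i)c(a,y)$.

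By Chevalley's theorem \cite{Che}, tensor products of finite-dimensional semisimple representations are semisimple in characteristic zero. So $\wedge^rE$ is a direct sum of irreducible subspaces. Let $U$ be one of them and let $c_U$ be the component of $c$ in $U$. By ergodicity, $c_U(a,\cdot)$ is either zero almost everywhere or non-zero almost everywhere. In the second case its essential values span an invariant subspace, which must be $U$.

Apply Lemma \ref{lem:ind} with $\tau_j=j$, taking for $Y_j$ the action of $\bar T_v^{-1}\bar T_u$ on $U$ divided by its norm. Since $S_ux_j=S_vx_j'$, we have $Y_jc_U(a,x_j)\wedge c_U(a,x_j')=0$. In the limit,
\[Yc_U(a,x)\wedge c_U(a,x')=0\]
for independent $x,x'$, with $Y\neq0$. If $c_U(a,\cdot)$ is non-zero, then $Yc_U(a,x)\neq0$ for a set of $x$ of positive measure. So $c_U(a,x')$ lies in a fixed line, and $\dim U=1$.

Thus for almost every $a\in A_0$, only one-dimensional summands occur in $c(a,\cdot)$. Let $\rho(w)$ be the ratio of two non-zero components of $c(a,\pi_aw)$. Then $\rho(uw)/\rho(w)$ depends only on $u$, so
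\[\rho(uw)/\rho(u\tilde w)=\rho(w)/\rho(\tilde w).\]
Take $u,w,\tilde w$ independent at random, with $|u|\to\infty$. The left side tends to $1$ in probability, because $\rho$ is a limit in probability of functions of finitely many letters. Hence $\rho$ is constant. It follows that $C_{a,W(a)}(y)$ is a constant subspace. It is invariant and of dimension $r$, contrary to the irreducibility of $E$.
\end{proof}

\subsection{Away from Schubert varieties}
\begin{prop}\label{prop:sch}
For almost every $a$ and almost every $y\in\Omega_a$, the following holds. For every subspace $W\subset E^m$ with $\dim W\geq d+2e$ and every linear map $M:E^m\to E$, the restriction $(\bar M_w-M)|_W$ is surjective for $\P_{a,y}$-almost every $w$.
\end{prop}
\begin{proof}
Fix $a$ as in Proposition \ref{prop:C}. For $W'$ of dimension $d+e+1$, put
\[\gamma(y,W')=\min_{\zeta\in E^*,\,\|\zeta\|=1}\iint\big\|\zeta(\bar M_w-\bar M_{w'})|_{W'}\big\|^2\dd\P_{a,y}(w)\dd\P_{a,y}(w').\]
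For each $W'$ this is positive for almost every $y$. It is continuous in $W'$, uniformly in $y$. By compactness of the Grassmannian, there are $\epsilon>0$ and finitely many sets $G_i\subset\Omega_a$ of positive measure such that, for every $W'$, we have $\gamma(\cdot,W')\geq\epsilon$ on some $G_i$. Call $w$ recurrent if $\pi_a(\sigma^nw)$ visits each $G_i$ infinitely often. By ergodicity, for almost every $y$, $\P_{a,y}$-almost every $w$ is recurrent. Fix such a $y$.

Suppose that for some $W,M$ and $r<e$, the set $F$ of words $w$ for which $(\bar M_w-M)|_W$ has rank $r$ has positive $\P_{a,y}$-measure. By martingale convergence, there is a recurrent $w\in F$ in the fibre of $y$ such that the conditional probability of $F$ given $[w|n]$ tends to $1$. Choose $\xi\in E^*\setminus\{0\}$ vanishing on the image of $(\bar M_w-M)|_W$. The kernel of this map has dimension at least $d+e+1$. Choose a subspace $W'$ of it of that dimension.

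Let $\tilde w\in F\cap[w|n]$, and let $b\in W$ satisfy $(\bar M_{\tilde w}-M)b=0$. Then $\xi(\bar M_{\tilde w}-\bar M_w)b=0$. Let $\zeta_n$ be the unit multiple of $\xi\bar T_{w|n}$. We have shown that the bounded functional
\[\zeta_n(\bar M_{\sigma^n\tilde w}-\bar M_{\sigma^nw})\]
vanishes on the kernel of $(\bar M_{\tilde w}-M)|_W$. The rank is constant on $F$. So as $n\to\infty$ this kernel converges to the kernel for $w$, uniformly in $\tilde w$. Hence the restriction of the functional to $W'$ tends uniformly to $0$. By the Markov property, $\gamma(\pi_a\sigma^nw,W')\to0$. This contradicts the recurrence of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
Choose $w^1,\dots,w^k$ one after another. For $2\leq l\leq k$, let $W_l$ be the common kernel of the maps $\bar M_{w^i}-\bar M_{w^1}$ with $1<i<l$. Then
\[\dim W_l\geq(m-k+2)e=(d+2)e\geq d+2e.\]
By Proposition \ref{prop:sch}, $\bar M_{w^l}-\bar M_{w^1}$ almost surely maps $W_l$ onto $E$. Hence $(\bar M_{w^l}-\bar M_{w^1})_{2\leq l\leq k}$ maps $E^m$ onto $E^{k-1}$.

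This holds for every quotient $E$ of the composition series. The map $(M_{w^l}-M_{w^1})_{2\leq l\leq k}$ respects the induced filtrations of $\R^{md}$ and $\R^{(k-1)d}$, so it is surjective. This is equivalent to the surjectivity of \eqref{equ:Phi}.
\end{proof}

\section{Large deviations on slices}\label{sec:ld}
Theorem \ref{thm:nc} concerns almost every fibre, whereas continuity requires control at every point. The \emph{slice} of $x\in\R^d$ at time $n$ is
\[\S_n(x)=\{u:|u|=n,\ x\in S_u^aB\}.\]
The \emph{weight} of a set $U$ of words is $q(U)=\sum_{u\in U}q_u$.

\subsection{Entropy of the fibres}
For a $\sigma$-invariant probability measure $\mu$, let $H_\mu(n)$ be the conditional entropy of $w|n$ given $\pi_aw$. Put $H_a(\mu)=\liminf_nH_\mu(n)/n$.

\begin{lem}\label{lem:ent}
For almost every $a$ and every $\sigma$-invariant probability measure $\mu$,
\[H_a(\mu)+\int\log q_{w_1}\dd\mu\leq0,\]
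and the inequality is strict unless $\mu=\P$.
\end{lem}
\begin{proof}
Let $Q$ run over the countably many Markov measures of finite order with uniform initial law and positive rational transition probabilities. For a word $u$, let $\omega(u)$ be the minimum of $Q[v]/|\det T_v|$ over all suffixes $v$ of $u$, including the empty one. For a large fixed integer $R$, we have
\[\sum_{u\in\S_n(\pi_aw)}\omega(u)\leq Z_n(a,w):=\sum_{|u|=n}\omega(u)\,\one\big\{(M_{w|Rn}-M_u)a\in T_u(2B)\big\}.\]
The word $u=w|n$ contributes at most $1$ to $Z_n$. Any other word is $u=zv$, where $z$ is its longest common prefix with $w$. By Lemma \ref{lem:trans}, its contribution to $\int_AZ_n\dd a$ is $\ll\omega(u)|\det T_v|\leq Q[v]$. So $\int_AZ_n\dd a\ll n$. By the Borel--Cantelli lemma, for almost every $a$ and every $Q$, we have $\int Z_n\dd Q\leq n^3$ for large $n$. Fix such an $a$.

Since $w|n\in\S_n(\pi_aw)$, two applications of Jensen's inequality give
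\begin{align*}
H_\mu(n)&\leq-\int\log\omega(w|n)\dd\mu+\int\log Z_n\dd\mu,\\
\int\log Z_n\dd\mu&\leq\sum_{|u|=Rn}\mu[u]\log\frac{\mu[u]}{Q[u]}+\log\int Z_n\dd Q.
\end{align*}
By the theorems of Shannon--McMillan--Breiman and Birkhoff, the limits
\[D_Q(w)=\lim_n\frac1n\log\frac{\mu[w|n]}{Q[w|n]},\qquad\theta(w)=\lim_n\frac1n\log q_{w|n}\]
exist $\mu$-almost everywhere and in $L^1(\mu)$. Define $D_\P$ in the same way. We have $D_Q,D_\P\geq0$ and $\theta\leq-s$, where $s=-\log\max q_i>0$.

The Birkhoff limit of $\frac1n\log(|\det T_{w|n}|/Q[w|n])$ is $D_Q-D_\P-\theta$. So $-\frac1n\log\omega(w|n)$ converges boundedly to the positive part of this function. Consequently
\begin{align*}
H_a(\mu)+\int\theta\dd\mu&\leq\int\max(D_Q-D_\P,\theta)\dd\mu+R\int D_Q\dd\mu\\
&\leq(R+1)\int D_Q\dd\mu-\int\min(D_\P,s)\dd\mu.
\end{align*}
Choosing $Q$ close to a Markov approximation of $\mu$ of high order makes $\int D_Q\dd\mu$ arbitrarily small. This proves the inequality. Equality forces $D_\P=0$. Then the entropy of $\mu$ equals $-\int\log p_{w_1}\dd\mu$, which means that $\mu=\P$.
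\end{proof}

\subsection{Regular words and branching}
Put $\lambda=-\sum p_i\log|\det T_i|$. Since $p_i<|\det T_i|<2^{-d}$, we have $d<\lambda<-\sum p_i\log p_i\leq\log m$. Fix $\lambda'$ with $\lambda<\lambda'<\log m$ and put $\chi=\lambda'-d+1>1$.

Call a word $u$ \emph{regular} if $|\det T_u|\geq2^{-\lambda'|u|}$. A regular word satisfies
\begin{equation}\label{equ:reg}
\|T_u^{-1}\|\leq\|T_u\|^{d-1}/|\det T_u|\leq2^{\chi|u|}.
\end{equation}

\begin{defi}
A tuple $(u^1,\dots,u^k)$ of words of the same finite length is transverse if $\vol(\Phi_{w^1,\dots,w^k})$ is bounded below by a positive constant, as each $w^l$ runs over the finite and infinite extensions of $u^l$. A set $U$ of words branches along this tuple if there is a word $z$ such that each $zu^l$ is a prefix of some element of $U$.
\end{defi}

\begin{prop}\label{prop:ld}
For almost every $a$, there are $c>0$ and a transverse tuple $(u^1,\dots,u^k)$ such that the following hold for large $n$, uniformly in $x$.
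\begin{itemize}
\item[(1)] $q(\S_n(x))\leq2^{o(n)}$.
\item[(2)] The words of $\S_n(x)$ which are not regular have weight at most $2^{-cn}$.
\item[(3)] Every $U\subset\S_n(x)$ with $q(U)>2^{-cn}$ branches along $(u^1,\dots,u^k)$.
\end{itemize}
\end{prop}
\begin{proof}
Long prefixes of a tuple given by Theorem \ref{thm:nc} form a transverse tuple, by continuity. There are countably many tuples of finite words. So for almost every $a$ there is a transverse tuple, of some length $N_0$, such that
\begin{equation}\label{equ:tuple}
\nu_a\{y:\P_{a,y}[u^l]>0\text{ for all }l\}>0.
\end{equation}

If one of the assertions fails, then along a subsequence there are sets $U_n\subset\S_n(x_n)$ with $q(U_n)\geq2^{\gamma n-o(n)}$, where $\gamma\geq0$. In case (1), $\gamma>0$. In case (2), $U_n$ contains no regular word. In case (3), for every word $z$ there is an index $l(z)$ such that $zu^{l(z)}$ is a prefix of no element of $U_n$. In the first two cases put $l(z)=1$.

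Choose $w\in U_n$ with probability proportional to $q_w$, and choose $J$ uniformly in $\{0,\dots,n-1\}$. Consider the triple
\[\big(\sigma^Jw,\ y_J=S_{w|J}^{-1}x_n,\ l(w|J)\big),\]
where the word is extended arbitrarily to an infinite one. Along a subsequence, it converges in law to a triple $(w^*,y,l)$. The law $\mu$ of $w^*$ is invariant, and $y=\pi_aw^*$.

Let $H$ denote Shannon entropy. Then $\log q(U_n)=H(w)+\mathbb E\log q_w$. Fix $N$, and let $\mathcal D$ be a finite partition of $B$ whose boundaries are null for the law of $y$. The prefix $w|J$ determines $y_J$ and $l(w|J)$. So the chain rule gives
\[H(w)\leq\frac nN\,H\big(w_{J+1}\cdots w_{J+N}\,\big|\,\mathcal D(y_J),\,l(w|J)\big)+O_N(1).\]
Letting $n\to\infty$ and then refining $\mathcal D$, we obtain
\begin{equation}\label{equ:lim}
\gamma\leq\frac1N\,H\big(w^*_1\cdots w^*_N\,\big|\,y,l\big)+\int\log q_{w_1}\dd\mu\quad\text{for every }N.
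\end{equation}
By Lemma \ref{lem:ent}, $\gamma=0$ and $\mu=\P$. This excludes case (1). It also excludes case (2), where $-\int\log|\det T_{w_1}|\dd\mu\geq\lambda'>\lambda$.

In case (3), the Markov property and Lemma \ref{lem:ent} give
\[H_\P(N_0)=N_0H_a(\P)\leq-N_0\int\log q_{w_1}\dd\P.\]
Comparing with \eqref{equ:lim}, we see that $w^*|N_0$ and $l$ are conditionally independent given $y$. By \eqref{equ:tuple}, the event $w^*\in[u^l]$ then has positive probability. By the definition of $l$ it has probability zero, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
It remains to prove Theorem \ref{thm:den}. The assumption $m\geq4$ is used only through $\log m\leq m-2$, which gives
\begin{equation}\label{equ:num}
1+\chi<\log m-d+2\leq m-d=k.
\end{equation}

\textbf{First step: exceptional sets.}
By Egorov's theorem, every subset of $A$ of positive measure contains a Borel set $G$ of positive measure on which Proposition \ref{prop:ld} holds uniformly, with a single $c$ and a single tuple. It suffices to prove the theorem on a subset of $G$ of positive measure. From now on, constants may depend on $G$.

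Put $g_{a,n}=f_{a,n+1}-f_{a,n}=\L_a^ng_{a,0}$. These functions are supported in $B_0$. Hence for $\ell\leq n'$,
\begin{equation}\label{equ:ren}
g_{a,n'}(x)=\sum_{u\in\S_\ell(x)}q_u\,g_{a,n'-\ell}(S_u^{-1}x).
\end{equation}
By Proposition \ref{prop:ld}(1), for $a\in G$ and $n'\leq n$, the weights of the slices and the norms $\|f_{a,n'}\|_\infty$ and $\|g_{a,n'}\|_\infty$ are all at most $2^{o(n)}$. So for fixed $0<\theta<\theta'$ and large $n$,
\begin{equation}\label{equ:inh}
|g_{a,n'}(x)|\geq2^{-\theta n}\ \Longrightarrow\ q\big(\{u\in\S_\ell(x):|g_{a,n'-\ell}(S_u^{-1}x)|\geq2^{-\theta'n}\}\big)\geq2^{-\theta'n}.
\end{equation}

Let $N=(m+1)d$. Equip $\R^N=\R^d\times\R^{md}$ with the distance $\max(|x-x'|,|a-a'|)$. Write $X^\delta$ for the open $\delta$-neighbourhood of a set $X$. A covering argument gives $|X^{t\delta}|\ll t^N|X^\delta|$ for $t\geq1$. Put $\delta_n=2^{-\chi n}$, and for $G'\subset G$ put
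\[X_n(\eta,G')=\{(x,a)\in\R^d\times G':|g_{a,n}(x)|\geq2^{-\eta n}\}.\]
We call $\beta>0$ \emph{admissible} if there are $\eta>0$ and $G'\subset G$ of positive measure such that $|X_n(\eta,G')^{\delta_n}|\leq2^{-\beta n}$ for large $n$.

\medskip\textbf{Second step: a first gain.}
\begin{lem}\label{lem:first}
Some $\beta>0$ is admissible.
\end{lem}
\begin{proof}
Let $\tilde g_n(x,a)$ be the sum of $q_ug_{a,0}(S_u^{-1}x)$ over the regular words of length $n$. The other words have exponentially small probability, by Hoeffding's inequality. Together with Lemma \ref{lem:L2}, this gives $\iint_{\R^d\times2A}|\tilde g_n|\ll2^{-\kappa'n}$ for some $\kappa'>0$.

Let $\eta<c$ and $(x,a)\in X_n(\eta,G)$. By Proposition \ref{prop:ld}(2), $|\tilde g_n(x,a)|\geq2^{-\eta n}/2$ for large $n$. Move $(x,a)$ by at most $\delta=2^{-2\eta n}\delta_n$. By \eqref{equ:reg}, each argument $S_u^{-1}x$ in $\tilde g_n$ moves by $O(2^{-2\eta n})$. So only words of the original slice contribute. As $g_{a,0}(x)$ is Lipschitz in $(x,a)$, the value of $\tilde g_n$ changes by at most $2^{-2\eta n+o(n)}$.

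Thus $|\tilde g_n|\geq2^{-\eta n}/4$ on $X_n(\eta,G)^\delta$, and
\[|X_n(\eta,G)^{\delta_n}|\ll2^{(2N\eta+\eta-\kappa')n}.\]
Take $\eta$ small.
\end{proof}

\textbf{Third step: from non-concentration to a larger gain.}
\begin{prop}\label{prop:amp}
If $\beta$ is admissible, so is every positive $\beta'<k\beta/(1+\chi)$.
\end{prop}
\begin{proof}
Let $\eta$ and $G_1$ witness that $\beta$ is admissible. Let
\[F_j(a)=\{x:(x,a)\in X_j(\eta,G_1)^{\delta_j}\}.\]
By Markov's inequality, there is $G'\subset G_1$ of positive measure such that
\begin{equation}\label{equ:F}
|F_j(a)|\leq j^22^{-\beta j}\quad\text{for all }a\in G'\text{ and all large }j.
\end{equation}
Fix $0<\epsilon<1/5$. Below, $C$ does not depend on $\epsilon$, and $n$ is large. Put
\[n_1=\lfloor\epsilon n\rfloor,\qquad j=\Big\lfloor\frac n{1+\chi}\Big\rfloor,\qquad n_2=n-n_1-j\geq n/4,\]
and $\eta'=\min\{\epsilon,\ c\epsilon/4,\ \eta/(4+4\chi)\}$. Write $X=X_n(\eta',G')$.

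\emph{We first find $k$ transverse families of descendants.} Let $(x,a)\in X$. By \eqref{equ:inh}, the words $u\in\S_{n_1}(x)$ with $|g_{a,n-n_1}(S_u^{-1}x)|\geq2^{-2\eta'n}$ have weight greater than $2^{-cn_1}$. By Proposition \ref{prop:ld}(3), there is a word $z$ such that each $zu^l$ is a prefix of one of them, say $v^l$.

Apply \eqref{equ:inh} again at the point $S_{v^l}^{-1}x$, with $\ell=n_2$, $\theta=2\eta'$ and $\theta'=3\eta'$. Then discard the words which are not regular, using Proposition \ref{prop:ld}(2). Note that $3\eta'n\leq\eta j$. For each $l$, we obtain a set $U_l$ of words of length $n-j$ extending $zu^l$, with $q(U_l)\geq2^{-C\epsilon n}$, such that every $w\in U_l$ satisfies
\begin{equation}\label{equ:desc}
(S_w^{-1}x,a)\in X_j(\eta,G_1),\qquad\|T_w^{-1}\|\leq2^{C_0\epsilon n}\delta_j/\delta_n.
\end{equation}
Here $C_0=\log\max\|T_i^{-1}\|$, and the second bound follows from \eqref{equ:reg}.

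\emph{We now localise.} Let $\delta=2^{-(C_0+1)\epsilon n}\delta_n$. Divide $\R^N$ into cubes of diameter $\delta_j/2$. For each cube $Q$ meeting $X^\delta$, choose $(x_Q,a_Q)\in X$ within distance $\delta$ of $Q$, and put $F=F_j(a_Q)$.

Let $(x',a')\in Q$ be within distance $\delta$ of some $(x,a)\in X$, and let $z$ and $U_l$ be associated with $(x,a)$. Then $|a-a_Q|<\delta_j$. By \eqref{equ:desc}, for $w\in U_l$ we also have $|(S_w^{a'})^{-1}x'-(S_w^a)^{-1}x|<\delta_j$. Hence $x'-M_wa'\in T_wF$. It follows that on $Q\cap X^\delta$,
\begin{equation}\label{equ:prod}
\sum_{|z|\leq n_1}\ \prod_{l=1}^k\Big(\sum_{w}q_w\,\one\{x'-M_wa'\in T_wF\}\Big)\geq2^{-C\epsilon n},
\end{equation}
where the $l$-th inner sum runs over the words of length $n-j$ extending $zu^l$.

Since $\|T_w\|\leq2^{-(n-j)}\leq\delta_j$, a word $w$ can contribute at a point of $Q$ only if $S_w^{a_Q}B$ lies in the ball of radius $C\delta_j$ around $x_Q$. Integrating $f_{a_Q,n-j}$ over this ball shows that these words satisfy
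\begin{equation}\label{equ:near}
\sum_wp_w\leq2^{\epsilon n}\delta_j^d.
\end{equation}

\emph{Finally we use the volume.} Let $w^l=z\tilde w^l$, where $\tilde w^l$ extends $u^l$. Then
\[x-M_{w^l}b=T_z(\tilde x-M_{\tilde w^l}b),\qquad\tilde x=T_z^{-1}(x-M_zb).\]
So $\Phi_{w^1,\dots,w^k}$ is obtained from $\Phi_{\tilde w^1,\dots,\tilde w^k}$ by invertible linear changes of variables on both sides. These changes and their inverses have norm at most $2^{C\epsilon n}$. As the tuple $(u^l)$ is transverse, $\vol(\Phi_{w^1,\dots,w^k})\geq2^{-C\epsilon n}$. By \eqref{equ:vol},
\[\int_Q\prod_{l=1}^kq_{w^l}\one\{x'-M_{w^l}a'\in T_{w^l}F\}\dd x'\dd a'\leq2^{C\epsilon n}|Q|\prod_{l=1}^k\frac{p_{w^l}|F|}{\delta_j^d}.\]
Sum this over the words by \eqref{equ:near}, and over the at most $2^{C\epsilon n}$ choices of $z$. With \eqref{equ:prod} and \eqref{equ:F}, we get
\[|Q\cap X^\delta|\leq2^{C\epsilon n}|F|^k|Q|\leq2^{C\epsilon n-k\beta j}|Q|.\]
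The cubes lie in a fixed bounded set. Summing over them and passing from $\delta$ to $\delta_n$ gives
\[|X^{\delta_n}|\leq2^{-(k\beta/(1+\chi)-C\epsilon)n}.\]
Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\textbf{Fourth step: conclusion.}
\begin{proof}[Proof of Theorem \ref{thm:den}]
By Lemma \ref{lem:first}, Proposition \ref{prop:amp} and \eqref{equ:num}, some $\beta>N\chi$ is admissible. The $\delta_n$-neighbourhood of a non-empty set has measure $\gg2^{-N\chi n}$. So there are $\eta>0$ and $G'\subset G$ of positive measure such that $X_n(\eta,G')$ is empty for large $n$. In other words,
\[\|f_{a,n+1}-f_{a,n}\|_\infty\leq2^{-\eta n}\quad\text{for }a\in G'\text{ and large }n.\]
Hence $f_{a,n}$ converges uniformly, at an exponential rate, to a continuous density $f_a$ of $\nu_a$.

The function $f_{a,n}$ is Lipschitz with constant at most $C^{n+1}$. Thus for every $n$,
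\[|f_a(x)-f_a(x')|\ll2^{-\eta n}+C^n|x-x'|.\]
Taking $n$ to be a small multiple of $\log(1/|x-x'|)$ shows that $f_a$ is H\"older continuous.
\end{proof}

\begin{thebibliography}{CJPPS}
\bibitem[BSS]{BSS} B.~B\'ar\'any, K.~Simon and A.~\'Spiewak. Universal projection theorems with applications to multifractal analysis and the dimension of every ergodic measure on self-conformal sets simultaneously. Preprint, 2024.
\bibitem[Che]{Che} C.~Chevalley. \emph{Th\'eorie des groupes de Lie, III}. Hermann, 1955.
\bibitem[CJPPS]{CJPPS} M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss and B.~Solomyak. Positive-measure self-similar sets without interior. \emph{Ergodic Theory Dynam. Systems} 26, 2006.
\bibitem[Fal]{Fal} K.~Falconer. The Hausdorff dimension of self-affine fractals. \emph{Math. Proc. Cambridge Philos. Soc.} 103, 1988.
\bibitem[FF]{FF} D.-J.~Feng and Z.~Feng. Typical self-affine sets with non-empty interior. arXiv:2209.09126.
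\bibitem[Fur]{Fur} H.~Furstenberg. Intersections of Cantor sets and transversality of semigroups. In \emph{Problems in Analysis}, Princeton Univ. Press, 1970.
\bibitem[JS]{JS} X.~Jin and T.~Sahlsten. Absolute continuity of projections and dimension conservation for self-similar sets and measures. arXiv:2609.29301.
\bibitem[JPS]{JPS} T.~Jordan, M.~Pollicott and K.~Simon. Hausdorff dimension for randomly perturbed self affine attractors. \emph{Comm. Math. Phys.} 270, 2007.
\bibitem[Kec]{Kec} A.~Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.
\bibitem[Li]{Li} J.~Li. Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55, 2022.
\bibitem[MY]{MY} C.~G.~Moreira and J.-C.~Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.} 154, 2001.
\bibitem[PS]{PS} Y.~Peres and W.~Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.} 102, 2000.
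\bibitem[Shm06]{Shm06} P.~Shmerkin. Overlapping self-affine sets. \emph{Indiana Univ. Math. J.} 55, 2006.
\bibitem[Shm19]{Shm19} P.~Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math.} 189, 2019.
\bibitem[Sol]{Sol} B.~Solomyak. Measure and dimension for some fractal families. \emph{Math. Proc. Cambridge Philos. Soc.} 124, 1998.
\bibitem[Tak]{Tak} Y.~Takahashi. Sums of two self-similar Cantor sets. arXiv:1808.05758.
\end{thebibliography}
\end{document}
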